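\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bU}{\mathbf U}
\newcommand{\FF}{\mathbb F}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Perf}{\mathrm{Perf}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
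\DeclareMathOperator{\fib}{fib}

\title[A 2-Categorification of the Quantum Toroidal Algebra]{A 2-Categorification of the Quantum Toroidal Algebra by Hecke Modifications on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Drinfeld double of the categorified Hall algebra of sheaves supported at a point of a surface. It is the monoidal category of coherent complexes on the groupoid of Hecke modifications of two-term complexes of rank $r$ on the formal plane. We prove that its Grothendieck ring is an explicit completion of an integral form of the whole quantum toroidal algebra $U_{q_1,q_2}(\ddot{gl}_1)$ at central charge $q^r$. This category, or its variant with fixed determinant, acts on the derived categories of Hilbert schemes and of moduli stacks of stable sheaves on every smooth projective surface. The main geometric input is that the groupoid is ind-proper and is stratified by relative position.
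\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Description of the Result}
Let $S$ be a smooth surface over $\mathbb C$. The quantum toroidal algebra $\bU_r$ of central charge $q^r$ (Definition \ref{def:toroidal}) acts on the Grothendieck groups of moduli spaces of rank $r$ sheaves on $S$ \cite{FT,SV,N1,N2}. Parts of this action have been lifted to derived categories:
\begin{itemize}
\item the positive half is categorified by the Hall category of Porta--Sala \cite{PS};
\item the commutators $[E_k,E_l]$ are lifted to exact triangles in \cite{N2};
\item the commutators $[E_k,F_l]$ are lifted to exact triangles by Zhao \cite{Z1,Z2}.
\end{itemize}
The last two are weak categorifications: they lift relations one at a time, and do not produce a monoidal category that acts. In \cite[Remark 1.3 and Section 1.5]{Z1}, Zhao raises the problems of finding a $2$-categorification of the whole algebra and a Drinfeld double of the Hall category.

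In this paper we construct such a category and compute its Grothendieck ring. Let $\X_r$ be the stack of perfect complexes of rank $r$ and Tor-amplitude $[-1,0]$ on a formal two-dimensional disk. The \emph{Hecke groupoid} is
$$\Hk_r=\{(\U,\U',\varphi)\mid \U,\U'\in\X_r,\ \varphi:\U\cong\U'\text{ away from the origin}\}.$$
Let $\cH$ be the Hall category of finite length modules on the disk. Put
$$R=\mathbb Z[q_1^{\pm1},q_2^{\pm1}]^{Sym},\qquad \FF=\mathbb Q(q_1,q_2),\qquad \Lambda=\mathbb Z[a_1,a_2,\dots,a_1^*,a_2^*,\dots,d^{\pm1}].$$
The generators of $\Lambda$ stand for $\wedge^i\U_0$, $\wedge^i\U_0^\vee$ and $\det\U_0$, where $\U_0$ is the derived fiber of $\U$ at the origin. The ring $\Lambda$ surjects onto the ring $\Lambda_{v|n}$ of supersymmetric Laurent polynomials in $v$ even and $n$ odd variables.

\begin{theorem}\label{main}
Let $r\in\mathbb Z$. The coherent complexes on $\Hk_r$ of bounded relative position form an idempotent complete monoidal stable $\infty$-category $\fU_r$ with the following properties.
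\begin{enumerate}
\item There are monoidal functors
$$E:\cH\to\fU_r,\qquad F:\cH^{rev}\to\fU_r,\qquad \Perf(\X_r)\to\fU_r.$$
\item The multiplication map
$$K(\cH)\otimes_R(R\otimes\Lambda)\otimes_RK(\cH)\to K(\fU_r),\qquad X\otimes c\otimes X'\mapsto E(X)\,c\,F(X')$$
is injective. Its image $\bU_r^R$ is a subring, the element $d$ is central in it, and
$$\bU_r^R\otimes_R\FF\cong\bU_r[d^{\pm1}].$$
\item The ring $K(\fU_r)$ is obtained from $\bU_r^R$ by completing the Cartan factor. Namely, in each degree the two rings have compatible exhaustive increasing filtrations, and on the graded pieces the inclusion is
$$M\otimes\Lambda\longrightarrow\varprojlim_n\, M\otimes\Lambda_{n+\rho|n}.$$
Here $M$ is the Grothendieck group of the stack of pairs of modules of given lengths with exactly $g_1$ and $g_2$ generators, and $\rho=r-g_1-g_2$.
\item The ring $\bU_r^R$ itself is the Grothendieck ring of a dense monoidal stable subcategory of $\fU_r$ which contains the images of $E$ and $F$.
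\end{enumerate}
\end{theorem}

By an action we mean a monoidal functor to an $\infty$-category of endofunctors.

\begin{theorem}\label{action}
Let $S$ be a smooth polarized projective surface and let $r\geq1$. Let $\mathfrak M$ be the derived stack of slope stable sheaves of rank $r$ with given $c_1$ and arbitrary $c_2$.
\begin{enumerate}
\item The category $\fU_r$ acts on $\Perf(\mathfrak M\times S)$.
\item There is a monoidal functor $\fU_r^{det}\to\fU_r$, inducing an isomorphism of Grothendieck rings, whose source acts in the same way on the moduli stacks with fixed determinant.
\item For every smooth quasi-projective surface $S$, the category $\fU_1^{det}$ acts on $\bigoplus_nD^b(S^{[n]}\times S)$. The generators $E_k$ and $F_k$ lift to objects which act through the kernels $\mathcal L^k\mathcal O_{S^{[n,n+1]}}$ and $\mathcal L^{k-1}\mathcal O_{S^{[n,n+1]}}[1]$ of \cite{Z1}.
\end{enumerate}
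\end{theorem}

No smoothness of $\mathfrak M$ is assumed. Two objects $X,X'$ with the same class fit into exact triangles $A\to X\oplus B\to C$ and $A\to X'\oplus B\to C$ \cite[Lemma 2.4]{T2}. Hence every identity in $\bU_r^R$ lifts to exact triangles of functors, on all these moduli spaces at once (compare \cite[Remark 1.2]{Z1}).

\begin{remark}
The completion in Theorem \ref{main} appears because $\X_r$ is not quasi-compact. The subcategory in part (4) is cut out by a condition on classes, so it is not closed under direct summands. We do not compute the Grothendieck group of the thick monoidal subcategory generated by $E$, $F$ and the tautological complexes, and we do not give generators and relations for the $2$-morphisms. Products are taken at a common point of $S$, as in the formula $\Phi(xy)=\Phi(x)\Phi(y)|_{\Delta_S}$ of \cite{N2,Z1}.
\end{remark}

\subsection{Outline of the Proof}
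A vector bundle on a surface cannot be modified at a point into another vector bundle. Two-term complexes behave better. Their modifications are lattices in a fixed module, and we show that $\Hk_r\to\X_r$ is ind-proper, like the affine Grassmannian. This gives the monoidal structure.

Two lattices $N,N'$ have a relative position $(a,b)$, given by their colengths in $N+N'$. The corresponding stratum parameterizes surjections $\U^+\to A\oplus A'$ onto modules of lengths $a$ and $b$. Since $\U^+$ is arbitrary, this stratum is pro-smooth over the stack of pairs $(A,A')$. We show that its fibers contribute exactly the supersymmetric Laurent polynomials to $K$-theory, and that all boundary maps vanish. Thus the stratification gives the triangular decomposition. The relations are then checked by a residue computation.

\subsection{The Double Categorified Hall Algebra}
The positive half has been studied categorically in \cite{PS,PT,GN,BLMa}. Left and right actions of Hall algebras by Hecke modifications are constructed in \cite{KV,DPS,G}. The double is usually defined either algebraically, as in \cite{RSYZ}, or as the algebra generated by two such actions on a chosen module. The category $\fU_r$ is defined without generators and without the choice of a module.

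\subsection{Other Related Work}
Convolution on a groupoid is the method of Nakajima \cite{Na}, and the passage to a limit of truncations goes back to Beilinson--Lusztig--MacPherson \cite{BLM}. Bridgeland \cite{Br} used complexes to double Ringel--Hall algebras. We treat spaces of infinite type as in the theory of Coulomb branches \cite{BFN,CW}. For the Jordan quiver that theory gives quotients of the algebra with trivial central charge, whereas Hilbert schemes have central charge $q$. The computation in Section \ref{sec:relations}, including the device of evaluating a commutator on $1$, follows Negu\c{t} \cite{N1}.

\subsection{The Organization of the Paper}
Theorem \ref{main} is proved in Section \ref{sec:proof} and Theorem \ref{action} in Section \ref{sec:action}. Before that:
\begin{description}
\item[Section \ref{sec:algebra}] we recall the algebras and prove a lemma on supersymmetric polynomials;
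\item[Section \ref{sec:geometry}] we prove that the Hecke groupoid is ind-proper and stratify it;
\item[Section \ref{sec:category}] we define $\fU_r$ and the functors $E$ and $F$;
\item[Section \ref{sec:strata}] we compute the $K$-theory of the strata.
\end{description}

\section{The Quantum Toroidal Algebra and Supersymmetric Polynomials}\label{sec:algebra}

Test rings $B$ are connective commutative dg algebras over $\mathbb C$. Stacks, fiber products and functors are derived, unless called classical or reduced. We abbreviate ``almost of finite presentation'' to afp.

Let $O=\mathbb C[[t_1,t_2]]$ with maximal ideal $\fm$, and put $O_B=B[[t_1,t_2]]$. Let $D_B^\circ$ be the complement of the origin in $\operatorname{Spec}O_B$. The group $\Gamma$ of automorphisms of $(O,\fm)$ is an extension of $GL_2$ by a pro-unipotent group. All stacks attached to the disk carry an action of $\Gamma$. \emph{We replace them by their quotients by $\Gamma$ without changing notation}, and take products over $B\Gamma$. Thus Grothendieck groups are modules over $K(B\Gamma)=R$, where $[\fm/\fm^2]=q_1+q_2$. Put $q=q_1q_2$ and
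$$g(z,w)=(z-q_1w)(z-q_2w)(z-w/q),\qquad \zeta(x)=\frac{(1-q_1x)(1-q_2x)}{(1-x)(1-qx)}.$$
Then
\begin{equation}\label{zeta}
\zeta(x/q)=\zeta(1/x),\qquad \frac{\zeta(w/z)}{\zeta(z/w)}=-\frac{g(z,w)}{g(w,z)}.
\end{equation}

\subsection{The Algebra $\bU_r$}
\begin{definition}\label{def:toroidal}
The $\FF$-algebra $\bU_r$ is generated by the coefficients of
$$E(z)=\sum_{k\in\mathbb Z}E_kz^{-k},\qquad F(z)=\sum_{k\in\mathbb Z}F_kz^{-k},\qquad H^\pm(z)=\sum_{l\geq0}H_l^\pm z^{\mp l}.$$
The $H_l^\pm$ commute with each other, $H_0^+=q^r$ and $H_0^-=1$. The other relations are
\begin{gather}
g(z,w)E(z)E(w)=-g(w,z)E(w)E(z),\qquad [[E_{k+1},E_{k-1}],E_k]=0,\label{EE}\\
g(z,w)E(z)H^\pm(w)=-g(w,z)H^\pm(w)E(z),\label{EH}
\end{gather}
the opposite relations for $F$, and, with $\delta(x)=\sum_{n\in\mathbb Z}x^n$,
\begin{equation}\label{EF}
[E(z),F(w)]=\frac{(1-q_1)(1-q_2)}{q-1}\,\delta(z/w)\,\bigl(H^+(z)-H^-(z)\bigr).
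\end{equation}
\end{definition}
For $r=1$ this is the algebra of \cite{Z1}, up to the sign of $F$. Let $\bU^+$ be the algebra with generators $E_k$ and relations \eqref{EE}, let $\bU^-$ be its opposite, and let $\bU^0$ be the polynomial ring in the $H_l^\pm$ with $l>0$. By \eqref{EH} and \eqref{EF}, the multiplication $\bU^+\otimes\bU^0\otimes\bU^-\to\bU_r$ is surjective.

\subsection{The Hall Category}
Let $\cC_a$ be the stack of $O_B$-modules $A$ which are locally free of rank $a$ over $B$ and supported at the origin. Before dividing by $\Gamma$, it is the formal completion of the derived commuting stack along the nilpotent locus. It is the colimit of the closed substacks $\cC_a^{(N)}$ on which $A\otimes\fm^N\to A$ is equipped with a null-homotopy. Put
$$\cH=\bigoplus_{a\geq0}\cH_a,\qquad\cH_a=\colim_N D^b(\cC_a^{(N)}).$$
This is monoidal under the Hall product \cite{PS}, in which we take the first factor to be the submodule. By d\'evissage $K(\cH_a)=K(\cC_a^{red})$. The universal module on $\cC_1^{red}$ is $\cL\otimes O/\fm$ for a line bundle $\cL$.

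\begin{theorem}[\cite{Sch,SV,VV,N3}]\label{hall}
The assignment $E_k\mapsto[\cL^k]$ defines an isomorphism $\bU^+\cong K(\cH)\otimes_R\FF$.
\end{theorem}
To match conventions, note that over $\FF$ the nilpotent and the full commuting stacks have the same $K$-theory. This $K$-theory embeds into the shuffle algebra \cite{VV} and is generated in length one \cite[Theorem 1.2]{N3}. (The line bundle twist in \cite{N3} only shifts the indices in a product of generators.) Our shuffle kernel is $\zeta(z/w)$ times the symmetric factor $(1-qz/w)(1-qw/z)$. For this kernel the subalgebra generated in length one is $\bU^+$ by \cite{Sch,SV}.

\subsection{Supersymmetric Polynomials}
For the class $u$ of a perfect complex and $c\in\Lambda$, define $c(u)$ by
$$a_i\mapsto\wedge^iu,\qquad a_i^*\mapsto\wedge^iu^\vee,\qquad d\mapsto\det u.$$
If $u$ has rank $\rho$, we give the symbol $\wedge(u/z)$ two expansions:
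\begin{equation}\label{expand}
\sum_{i\geq0}(-z)^{-i}\wedge^iu\ \text{ at }\infty,\qquad(-z)^{-\rho}\det u\sum_{i\geq0}(-z)^i\wedge^iu^\vee\ \text{ at }0.
\end{equation}
We write $\oint$ for the constant term at $\infty$ minus the constant term at $0$. For a rational function $\phi$, this is the sum of the residues of $\phi(z)dz/z$ on $\mathbb C^*$.

Let $P_{v|n}=\mathbb Z[x_1^{\pm1},\dots,x_v^{\pm1},y_1^{\pm1},\dots,y_n^{\pm1}]^{S_v\times S_n}$. Let $ev_{v|n}:\Lambda\to P_{v|n}$ be evaluation at $u=\sum x_i-\sum y_j$, and let $\Lambda_{v|n}$ be its image. This is the ring of supersymmetric Laurent polynomials of Sergeev--Veselov \cite{SeV}. Setting $x_v=y_n$ turns $ev_{v|n}$ into $ev_{v-1|n-1}$. Put $\Delta=\prod_{i,j}(1-y_j/x_i)$. The following facts are standard, and we include proofs.

\begin{lemma}\label{super}
\begin{enumerate}
\item The ring $\Lambda_{v|n}$ contains $\Delta P_{v|n}$. If $ev_{v|n}(c)\in\Delta P_{v|n}$, then $ev_{v-i|n-i}(c)=0$ for $0<i\leq\min(v,n)$.
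\item For every abelian group $M$ and every $\rho\in\mathbb Z$, the map $M\otimes\Lambda\to\prod_nM\otimes P_{n+\rho|n}$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Weyl characters $s_\lambda(y^{-1})$ of $GL_n$ generate $P_{v|n}$ as a $\Lambda_{v|n}$-module, because $\sum x_i=u+\sum y_j$. Consider the element
$$\oint\cdots\oint z_1^{\lambda_1}\cdots z_n^{\lambda_n}\prod_{i<j}(1-z_i/z_j)\prod_j\wedge(u^\vee/z_j)$$
of $\Lambda$. After evaluation, the poles in each variable are at the points $y_j^{-1}$. The middle factor kills the terms with a repeated pole. By the Weyl character formula, the other terms add up to $\Delta s_\lambda(y^{-1})$. The second assertion holds because $\Delta$ vanishes at $x_v=y_n$.

(2) It suffices to show that $ev_{v|n}$ is split injective on the subring generated by $d^{\pm1}$ and the $a_i,a_i^*$ with $i\leq k$, when $n>k$ and $v>2k$. Specialize the elementary symmetric functions of $y$ by $e_n(y)=1$ and $e_i(y)=0$ for $0<i<n$. The generators become $e_v(x)^{\pm1}$, $e_i(x)$ and $e_{v-i}(x)/e_v(x)$. These are part of a system of coordinates of $\mathbb Z[e_1(x),\dots,e_{v-1}(x),e_v(x)^{\pm1}]$.
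\end{proof}

\section{The Geometry of the Hecke Groupoid}\label{sec:geometry}

\begin{definition}
A \emph{two-term complex} over $B$ is a perfect $O_B$-module $\U$ of Tor-amplitude $[-1,0]$. Let $\X=\X_r$ be the stack of two-term complexes of rank $r$, and let $\X^\circ(B)$ be the space of perfect complexes on $D_B^\circ$. The \emph{Hecke groupoid} is $\Hk=\X\times_{\X^\circ}\X$, with projections $p_1,p_2:\Hk\to\X$.
\end{definition}
We do not require $H^{-1}(\U)=0$. The first goal of this section is the following.

\begin{proposition}\label{indproper}
We have $\Hk=\colim_N\Hk^{(N)}$, where $p_1:\Hk^{(N)}\to\X$ is schematic, proper and locally of finite presentation, and the transition maps are closed embeddings.
\end{proposition}

\subsection{Lattices}
Put $\U^\circ=R\Gamma(D_B^\circ,\U)$. We have
\begin{equation}\label{cone}
\cone(\U\to\U^\circ)=\U\otimes_OH^2_\fm(O)[-1].
\end{equation}

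\begin{lemma}\label{lattice}
Let $B$ be classical and $\U\in\X(B)$.
\begin{enumerate}
\item A modification $\U'$ of $\U$ is determined, up to a contractible choice, by the submodule $H^0(\U')\subset H^0(\U^\circ)$, which we call its \emph{lattice}.
\item A morphism of modifications $\U'\to\U''$ over $\U^\circ$ exists if and only if the lattices are nested, and it is then unique.
\item If $B$ is a field, the lattices are exactly the submodules commensurable with $H^0(\U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{cone}, the cone of $\U'\to\U^\circ$ lies in degrees $\geq0$. Hence $H^0(\U')$ injects into $H^0(\U^\circ)$, and $\U'$ is the preimage of this submodule in $\tau^{\leq0}\U^\circ$. The maps from a connective complex to a complex in degrees $\geq0$ form a discrete space, and are determined on $H^0$. This proves (1) and (2).

Over a field, lattices are finitely generated and their quotients in $H^0(\U^\circ)$ are $\fm$-power torsion, so they are commensurable. Conversely, the preimage $\U'$ of a commensurable submodule is perfect and connective, and its cone \eqref{cone} lies in degrees $\geq0$. Suppose that the minimal free model of $\U'$ starts in degree $i$. Its differential kills the socle of $H^2_\fm(O)$, so the cone has cohomology in degree $i+1$. Thus $i\geq-1$.
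\end{proof}

\begin{proof}[Proof of Proposition \ref{indproper}]
Let $\Hk^{(N)}$ be the stack of $\U\in\X$ with a factorization
$$\U\otimes\fm^N\xrightarrow{\ \alpha\ }\U'\xrightarrow{\ \beta\ }\U\otimes(\fm^N)^\vee$$
of the canonical map, where $\U'\in\X$ and $\alpha,\beta$ are invertible on $D_B^\circ$. We have $R\Gamma(D_B^\circ,\mathcal O)=\colim_NO_B\otimes(\fm^N)^\vee$. Thus a point of $\colim_N\Hk^{(N)}$ is a pair of isomorphisms on $D_B^\circ$ with a homotopy $\beta\alpha\simeq id$. This is a point of $\Hk$.

Let $\cQ$ be the cone of the canonical map. A factorization is the same as an exact triangle $\cQ'\to\cQ\to\cQ''$ of perfect complexes supported at the origin, with $\cQ'=\cone\alpha$ and $\cQ''=\cone\beta$. Since $\U\otimes\fm^N$ is connective, $\U'$ is connective if and only if $\cQ'$ is. Since $\U\otimes(\fm^N)^\vee$ has Tor-amplitude $\geq-1$, the same holds for $\U'$ if and only if $\cQ''$ has Tor-amplitude $\geq-2$ over $O_B$. Computing with the Koszul complex of $t_1,t_2$ over the residue fields of $B$, we find that $\U'$ is two-term if and only if
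\begin{equation}\label{amp}
\cQ'\text{ is connective, and }\cQ''\text{ has Tor-amplitude }\geq0\text{ over }B.
\end{equation}

Now allow $\cQ'$ to be any perfect complex with finite support on $\mathbb A^2_B$. The conditions \eqref{amp} are open. By \cite{TV}, the maps $\cQ'\to\cQ$ which satisfy them form an Artin stack locally of finite presentation over $B$. It suffices to show that its classical truncation is projective and that $\cQ'$ is automatically supported at the origin.

So let $B$ be classical. The cone of $\fm^N\to(\fm^N)^\vee$ has cohomology of finite length in degrees $0$ and $1$, and is represented by a complex of finite length modules in these degrees. Hence, locally on $B$, we have $\cQ=[Q^{-1}\to Q^0\to Q^1]$, where the $Q^i$ are $\fm$-power torsion modules, finite and free over $B$. Put $\mathcal N=[Q^{-1}\to Q^0]$, so that $\cQ=\fib(\mathcal N\to Q^1)$. A map $\cQ'\to\cQ$ is the same as a factorization $\mathcal N\to P\to Q^1$, where
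$$\cQ'=\fib(\mathcal N\to P),\qquad\cQ''=\fib(P\to Q^1).$$
The conditions \eqref{amp} say that $P$ is locally free over $B$ and that $Q^0\to P$ is surjective. The remaining conditions are that the kernel of $Q^0\to P$ is stable under $t_1,t_2$, contains the image of $Q^{-1}$, and maps to zero in $Q^1$. They define a closed subscheme of the Grassmannians of $Q^0$, as required.

Finally, for classical $B$ the cone of $\U\otimes(\fm^N)^\vee\to\U^\circ$ and the complex $\cQ''$ lie in degrees $\geq0$. As in Lemma \ref{lattice}, first $\beta$ and then $\alpha$ are unique if they exist. So the transition maps are proper monomorphisms on classical truncations, that is, closed embeddings.
\end{proof}

\subsection{Charts}\label{sec:charts}
For a point $\U$ of $\X$ over a field, put $\mu(\U)=\dim H^{-1}(\U_0)$. Let $\X_{\leq n}$ be the open substack where $\mu\leq n$. Let $V=\mathbb C^{n+r}$, $W=\mathbb C^n$ and
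$$\mathbb M=\Hom_O(W\otimes O,V\otimes O),\qquad G=(GL(V\otimes O)\times GL(W\otimes O))\rtimes\Gamma.$$
Here $\mathbb M$ is the spectrum of a polynomial ring in countably many variables. Let $\mathbb H\to\mathbb M$ be the group scheme whose fiber at $s$ consists of the $h:V\otimes O\to W\otimes O$ with $1+sh$ invertible. Its product is $h+h'+hsh'$. It maps to the stabilizer of $s$ by $h\mapsto(1+sh,1+hs)$.

\begin{lemma}\label{gerbe}
The map $[\mathbb M/G]\to\X_{\leq n}$ sending $s$ to $\cone(s)$ is a gerbe with relative inertia $\mathbb H$.
\end{lemma}
\begin{proof}
The source parameterizes complexes $\U$ with a map from a bundle of rank $n+r$ which is surjective on $H^0$. Such a map exists locally on $B$ by Nakayama's lemma. Two such maps differ by a morphism of bundles, which may be altered by any $sh$. Over a residue field, two surjections from the same vector space differ by an automorphism, so locally this morphism can be made invertible. The automorphisms of a given map are the points of $\mathbb H$.
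\end{proof}

We call $[\mathbb M/G]$ the $n$-th chart. The nerve of the $2$-groupoid $(\mathbb M,G,\mathbb H)$ presents $\X_{\leq n}$ by a simplicial scheme. Its terms are quasi-compact open subsets of infinite affine spaces, and its face maps are flat. We use two consequences.

\begin{enumerate}
\item[(C1)] Let $Z\to\X_{\leq n}$ be schematic, quasi-compact, separated and afp. A finitely presented sheaf on $Z^{cl}\times_\X\mathbb M$ descends to a finite-dimensional affine space, so it has finite Tor-dimension over $\mathbb M$. Hence the bounded coherent complexes on $Z$ are exactly the complexes which are perfect relative to $\X$. Their category $D^b(Z)$ has a bounded $t$-structure with heart $Coh(Z^{cl})$.
\item[(C2)] If $Z$ is also classical, then $Coh(Z)$ consists of the $G$-equivariant finitely presented sheaves on $Z\times_\X\mathbb M$ on which $\mathbb H$ acts trivially. It is a filtered colimit, along exact functors, of the noetherian categories defined in the same way modulo high powers of $\fm$. So coherent sheaves and their subsheaves extend from quasi-compact open substacks. Quillen's localization and d\'evissage theorems \cite{Q} apply to the groups $K_i(Z)=K_i(Coh(Z))$. We write $K=K_0$.
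\end{enumerate}

\subsection{The Triple Moduli Stacks}
Let $\Hk_a^+$ and $\Hk_a^-$ parameterize exact triangles
$$\U\to\U'\to A\qquad\text{and}\qquad\U'\to\U\to A$$
respectively, with $\U,\U'\in\X$ and $A\in\cC_a$. They map to $\Hk$, and we denote their maps to $\cC_a$ by $\pi$.

\begin{lemma}\label{flat}
The maps $\pi$ are flat. If $C\subset\cC_a^{(N)}$ is an afp closed substack, then $p_1:\pi^{-1}(C)\to\X$ is schematic, proper and afp.
\end{lemma}
\begin{proof}
The duality $\U\mapsto\U^\vee[1]$, $A\mapsto A^\vee[2]$ exchanges the two stacks and replaces $r$ by $-r$. So we consider $\Hk_a^-$. As $A$ has Tor-amplitude $[-2,0]$, the fiber of a map $\U\to A$ is two-term if and only if the map is surjective on $H^0$. On a chart, the data are a surjection $\phi:V\otimes O\to A$ and a linear map $s:W\to\ker\phi$. They form a vector bundle of infinite rank over an open subset of a vector bundle over $\cC_a$. This gives flatness. For fixed $s$, the data are cut out by the finitely many equations $\phi s|_W=0$, and the classical truncation of $\pi^{-1}(C)$ is closed in a Grassmannian of $V\otimes O/\fm^N$.
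\end{proof}

The \emph{relative position} of a point of $\Hk$ over a field, with lattices $N$ and $N'$, is
$$(a,b)=\bigl(\ell((N+N')/N),\ \ell((N+N')/N')\bigr).$$
Under composition $a-b$ is additive, and $a$ and $b$ are subadditive. Let $Y_{a,b}$ be the set of points of relative position $(a-i,b-i)$ for some $i\geq0$.

Let $\fZ_{a,b}$ be the restriction of $\Hk_a^+\times_\X\Hk_b^-$ to $\cC_a^{red}\times\cC_b^{red}$. It parameterizes diagrams
$$\U\to\U^+\leftarrow\U'$$
with cones $A$ and $A'$. Let $\fZ^\circ_{a,b}$ be the open substack where $\U^+\to A\oplus A'$ is surjective on $H^0$. By the argument of Lemma \ref{flat} it is pro-smooth over $\cC_a^{red}\times\cC_b^{red}$, hence classical and reduced.

\begin{proposition}\label{strata}
\begin{enumerate}
\item The set $Y=Y_{a,b}$ is closed. The map $\fZ^\circ_{a,b}\to\Hk\setminus Y_{a-1,b-1}$ is a closed embedding onto the locus of relative position $(a,b)$.
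\item Define a function $\nu$ on $Y$ by $\nu=\mu(\U^+)-2b'$ on $\fZ^\circ_{a',b'}$. The sets $Y_m=\{\nu\leq m\}$ are quasi-compact and open in $Y$, and they are cofinal with the sets $Y\cap p_1^{-1}(\X_{\leq n})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{lattice}, a point of $\fZ_{a,b}$ over a field is a pair $N,N'$ with a lattice $N^+\supset N+N'$ in which they have colengths $a,b$. It lies in $\fZ^\circ_{a,b}$ if and only if $N^+=N+N'$. Hence $Y$ is the union of the images of the $\fZ_{a-i,b-i}$, which are proper over $\X$. Moreover $\fZ_{a,b}^\circ$ is the preimage of the complement of $Y_{a-1,b-1}$, so the map in question is proper. On $\fZ^\circ_{a,b}$ the equality $N^+=N+N'$ holds over every classical ring. So the map is a monomorphism by Lemma \ref{lattice}.

(2) Suppose that $\widetilde\U$ contains $\U^+$ with colength $i$. The first Tor group of the quotient with the residue field has dimension at most $2i$, so $\mu(\widetilde\U)\leq\mu(\U^+)+2i$. Therefore $\{\nu>m\}$ is the union of the images of the closed sets $\{\mu(\widetilde\U)-2b'>m\}\subset\fZ_{a',b'}$, where $\widetilde\U$ is the middle term. These images are closed and constructible. The long exact sequence of Tor groups also shows that $\nu-\mu(\U)$ is bounded on $Y$.
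\end{proof}
We give $Y$ and $Y_m$ their reduced structures.

\section{The Monoidal Category $\fU_r$}\label{sec:category}

\subsection{Convolution}
A \emph{correspondence} from $n$ to $n'$ is a map
$$Z\to\X_{\leq n}\times_{\X^\circ}\X_{\leq n'}$$
such that $Z\to\X_{\leq n}$ is schematic, proper, afp and of finite Tor-dimension. By (C1), the last condition says that $\mathcal O_Z$ is bounded. Correspondences compose by fiber product. The convolution of $\cK\in D^b(Z)$ and $\cK'\in D^b(Z')$ is
$$\cK*\cK'=pr_Z^*\cK\otimes pr_{Z'}^*\cK'\in D^b(Z\times_\X Z').$$
It is bounded because $\cK'$ is relatively perfect. Maps between correspondences are proper. By base change and the projection formula, convolution commutes with push-forward along them, coherently in all variables \cite[Part III]{GR}. Hence the categories
$$\fU(n,n')=\colim_ZD^b(Z)$$
are the morphism categories of a category enriched in stable $\infty$-categories. The inclusions $\X_{\leq n}\subset\X_{\leq n+1}$ are correspondences, and they define an ind-object. Its endomorphisms form the monoidal stable $\infty$-category
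$$D^b(\Hk):=\varprojlim_n\fU(n),\qquad\text{where }\fU(n)=\colim_{n'}\fU(n,n').$$
The transition functors of the limit are restrictions to open substacks.

\begin{lemma}\label{heart}
The category $\fU(n)$ has a bounded $t$-structure, whose heart is the category of coherent sheaves on the classical ind-stack $p_1^{-1}(\X_{\leq n})^{cl}$.
\end{lemma}
\begin{proof}
The Postnikov truncations $\tau_{\leq k}\Hk^{(N)}|_{\X_{\leq n}}$ are correspondences. We claim that they are cofinal. Any correspondence $Z$ is presented by a simplicial derived scheme with quasi-compact separated terms, all $k$-truncated for one $k$. The spaces of maps over $\X$ from these terms to $\Hk^{(N)}$ are $k$-truncated. So the space of maps from $Z$ is computed by a finite limit, and commutes with the colimit over $N$. This proves the claim. The transition functors are push-forwards along closed embeddings, so they are $t$-exact, and the lemma follows from (C1).
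\end{proof}

\begin{definition}
For $Y=Y_{a,b}$, let $\fU_Y\subset D^b(\Hk)$ consist of the objects whose cohomology sheaves are supported on $Y$. Let $\fU_r$ consist of the objects supported on a finite union of such sets.
\end{definition}

The subcategory $\fU_r$ is monoidal, because relative position is subadditive. It is idempotent complete, because each $\fU(n)$ has a bounded $t$-structure. It is graded by $a-b$, and each graded piece is an increasing union of categories $\fU_Y$.

\subsection{The Functors $E$ and $F$}
Push-forward along the diagonal $\X\to\Hk$ gives a monoidal functor $\Perf(\X)\to\fU_r$.

An object $X\in\cH_a$ is pushed forward from a Postnikov truncation $C$ of some $\cC_a^{(N)}$. By Lemma \ref{flat}, the stack $\pi^{-1}(C)\subset\Hk_a^\pm$ restricts to a correspondence over each $\X_{\leq n}$. We define $E(X)$ and $F(X)$ to be the complex $\pi^*X$ on $\Hk_a^+$ and on $\Hk_a^-$ respectively.

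A chain $\U^{(0)}\to\cdots\to\U^{(k)}$ of modifications in $\Hk^+$ is the same as its composite together with a filtration of $\cone(\U^{(0)}\to\U^{(k)})$ with flat quotients. Thus, for every $k$, the composition map of $\Hk^+$ is the base change of the map which forgets the filtration in the Hall correspondence. Base change makes $E$ monoidal. For $\Hk^-$ the filtration runs in the opposite direction, so $F$ reverses products.

\begin{lemma}\label{square}
For $X\in\cH_a$ and $X'\in\cH_b$, the objects $E(X)*F(X')$ and $F(X')*E(X)$ are supported on $Y_{a,b}$ and are isomorphic away from $Y_{a-1,b-1}$.
\end{lemma}
\begin{proof}
The second object lives on the stack of diagrams $\U\leftarrow\U^-\to\U'$. At a point of relative position $(a,b)$, the lattice of $\U^-$ is $N\cap N'$. Away from $Y_{a-1,b-1}$, the formulas
$$\U^-=\fib(\U^+\to A\oplus A'),\qquad\U^+=\cone(\U^-\to\U\oplus\U')$$
produce two-term complexes, as one checks over fields by Lemma \ref{lattice}. They are inverse isomorphisms of the two stacks over $\Hk\times\cC_a\times\cC_b$.
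\end{proof}

\section{The $K$-theory of the Strata}\label{sec:strata}

Call a stack $Z$ \emph{pure} if $K_0(Z)\otimes\mathbb C^*\to K_1(Z)$ is surjective. If $Z'\subset Z$ is closed with pure complement, then $K_1(Z)\to K_1(Z\setminus Z')$ is surjective. Hence
\begin{equation}\label{ses}
0\to K(Z')\to K(Z)\to K(Z\setminus Z')\to0
\end{equation}
is exact. If $Z'$ is pure as well, then so is $Z$.

Let $\cC_a^g\subset\cC_a^{red}$ be the reduced locus where $\dim A/\fm A=g$. For $Y=Y_{a,b}$ put
$$T_Y=\bigoplus_{i\geq0}K(\cH_{a-i})\otimes_RK(\cH_{b-i})\otimes\Lambda.$$
The product $E(X)*c*F(X')$ defines a map $T_Y\to K(\fU_Y)$. Restriction and d\'evissage give maps $K(\fU_Y)\to K(Y_m)$. The purpose of this section is to prove:

\begin{proposition}\label{graded}
The stack $Y_m$ is pure. The groups $T_Y$ and $K(Y_m)$ have finite filtrations indexed by the strata $\cC^{g_1}_{a'}\times\cC^{g_2}_{b'}$, where $(a',b')=(a-i,b-i)$. These filtrations are compatible with changing $m$ and $Y$. The map $T_Y\to K(Y_m)$ preserves them, and its graded pieces are
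$$id\otimes ev:\ M\otimes\Lambda\to M\otimes\Lambda_{n+\rho|n},$$
where $M=K(\cC^{g_1}_{a'}\times\cC^{g_2}_{b'})$, $n=m+2b'$ and $\rho=r-g_1-g_2$. The target is zero if $n$ or $n+\rho$ is negative.
\end{proposition}

We use the following facts from \cite{T1}. Equivariant $K$-theory is unchanged by passing to an affine bundle or to a Levi subgroup. For a product $L$ of general linear groups with maximal torus $T$, we have $K_*^T=K_*^L\otimes_{R(L)}R(T)$, and $R(T)$ is free over $R(L)$.

\subsection{The Strata of the Commuting Stack}
\begin{lemma}\label{commuting}
The stack $\cC_a^{g_1}\times\cC_b^{g_2}$ is pure. Its Grothendieck group is a projective $R$-module and equals $K(\cC_a^{g_1})\otimes_RK(\cC_b^{g_2})$.
\end{lemma}
\begin{proof}
Let $P$ be the reduced scheme of submodules of colength $a$ in $O^g$ which are contained in $\fm O^g$. Then $[P/GL_g]\to\cC_a^g$ is the affine bundle of linear splittings of $A\to A/\fm A$. Hence $K_*(\cC_a^g)=K_*^{L}(P)$, where $L=GL_g\times GL_2$.

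The punctual Quot scheme of $O^g$ is the central fiber of the projective map from the smooth moduli space of framed sheaves to the Uhlenbeck space. Choose a generic cocharacter of $T\subset L$ whose weights on $t_1,t_2$ are positive and much larger than those on $\mathbb C^g$. It contracts the Uhlenbeck space. So the central fiber is paved by Bia{\l}ynicki-Birula cells, each of which is a representation of $T$ \cite[Section 3]{NY}. A cell consists of the submodules with a given module of lowest terms. By our choice of weights, a submodule lies in $\fm O^g$ if and only if its module of lowest terms does. Thus $P$ is a union of cells.

A product of two such schemes is paved by the products of cells. By induction on cells, its $T$-equivariant $K$-theory is pure, is free over $R(T)$, and satisfies the K\"unneth formula. Since $R(T)$ is free over $R(L)$ and $R(L)$ is free over $R$, the lemma follows.
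\end{proof}

\subsection{The Fibers}
Fix a stratum $\cC=\cC_a^{g_1}\times\cC_b^{g_2}$. Put $M=K(\cC)$ and $\rho=r-g_1-g_2$. Let $\bar A$ be the vector bundle $(A\oplus A')/\fm(A\oplus A')$ on $\cC$. Let $Z_n$ be the part of $\fZ^\circ_{a,b}$ over $\cC$ where $\mu(\U^+)\leq n$. It is empty unless $n\geq0$ and $n+\rho\geq0$.

\begin{lemma}\label{fiber}
The stack $Z_n$ is pure. The map $X\otimes c\mapsto\pi^*X\cdot c([\U_0^+]-[\bar A])$ induces an isomorphism
$$M\otimes\Lambda_{n+\rho|n}\cong K(Z_n).$$
\end{lemma}
\begin{proof}
Let $\Sigma_n=Z_n\setminus Z_{n-1}$. Let $\widetilde Z_n$ and $\widetilde\Sigma_n$ be the pull-backs to the $n$-th chart for $\U^+$. The stack $\widetilde Z_n$ parameterizes a point of $\cC$, a surjection $\phi:V\otimes O\to A\oplus A'$, and a linear map $s:W\to\ker\phi$, modulo the group of the chart.

We replace $GL(V\otimes O)\times GL(W\otimes O)$ by $GL(V)\times GL(W)$. The choices of $s$ form a vector bundle. The choices of $\phi$ with a given reduction $\bar\phi:V\twoheadrightarrow\bar A$ form an affine bundle. So do the splittings of $\bar\phi$, and the stack of $(\bar\phi,W)$ with a splitting is $\cC\times BGL(V_1)\times BGL(W)$, where $V_1=\ker\bar\phi$ has rank $n+\rho$. Working modulo high powers of $\fm$ as in (C2), we obtain
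$$K_*(\widetilde Z_n)=K_*(\cC)\otimes P_{n+\rho|n}.$$

The reduction of $s$ modulo $\fm$ is a map $s_0:W\to V_1$. The linear map $s\mapsto s_0$ is surjective, because $V\otimes\fm\to\fm(A\oplus A')$ is surjective. Its kernel is $\widetilde\Sigma_n$. Hence $K_*(\widetilde\Sigma_n)$ is given by the same formula. By the Koszul resolution, the push-forward $K(\widetilde\Sigma_n)\to K(\widetilde Z_n)$ is multiplication by $\Delta$. It is injective, because $M$ is torsion free.

On $\widetilde\Sigma_n$ we have $s\equiv0$ modulo $\fm$. So the $\fm$-adic filtration of $\mathbb H$ has vector groups as its quotients. A nonzero coherent sheaf on $\widetilde\Sigma_n$ therefore has a nonzero subsheaf of $\mathbb H$-invariants. This subsheaf is equivariant, since $\mathbb H$ is flat and normalized by $G$. By noetherian induction modulo a power of $\fm$, every coherent sheaf on $\widetilde\Sigma_n$ has a finite filtration with quotients in $Coh(\Sigma_n)$. D\'evissage gives $K_*(\Sigma_n)=K_*(\widetilde\Sigma_n)$. Thus $\Sigma_n$ is pure by Lemma \ref{commuting}, and $Z_n$ is pure by induction.

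For $j\leq n$, let $res_j:K(Z_n)\to M\otimes P_{j+\rho|j}$ be the flat pull-back to $\widetilde Z_j$. We claim that these maps are jointly injective. By induction, a class killed by $res_j$ for all $j<n$ comes from $K(\Sigma_n)$. On that group $res_n$ is multiplication by $\Delta$, which proves the claim.

On the image of $M\otimes\Lambda$, the map $res_j$ is $id\otimes ev_{j+\rho|j}$. As $M$ is flat over $\mathbb Z$, the map of the lemma is therefore well defined and injective.

For surjectivity, let $\xi\in K(Z_n)$. By induction we may assume that $\xi$ vanishes on $Z_{n-1}$. Then $res_n(\xi)\in M\otimes\Delta P_{n+\rho|n}$. By Lemma \ref{super}(1), some element of $M\otimes\Lambda$ has the same images as $\xi$ under all the $res_j$. That element maps to $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graded}]
Order the strata first by increasing $b'$ and then by decreasing $g_1+g_2$. Filter both groups by supports. The corresponding pieces of $Y_m$ are the stacks $Z_{m+2b'}$, by Proposition \ref{strata}. They are pure, so $Y_m$ is pure, and \eqref{ses} identifies the graded pieces of $K(Y_m)$ with the groups $K(Z_{m+2b'})$. By Lemma \ref{commuting} and \eqref{ses}, the graded pieces of $T_Y$ are the groups $M\otimes\Lambda$.

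For complexes $X,X'$ on the reduced stacks, the product $E(X)*c*F(X')$ is the class $\pi^*(X\boxtimes X')\cdot c(\U_0^+)$ on $\fZ_{a',b'}$. So the graded map is the map of Lemma \ref{fiber}, composed with the substitution $u\mapsto u+[\bar A]$. This substitution is an automorphism of $M\otimes\Lambda$ which does not depend on $m$. We absorb it into the identification of the graded pieces.
\end{proof}

\section{The Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The Triangular Decomposition}
By Proposition \ref{graded} and Lemma \ref{limit} of the appendix,
\begin{equation}\label{lim}
K(\fU_Y)=\varprojlim_mK(Y_m).
\end{equation}
The transition maps on the graded pieces are surjective, so the inverse limit commutes with passing to graded pieces. Thus the graded pieces of $T_Y\to K(\fU_Y)$ are the maps
\begin{equation}\label{hat}
M\otimes\Lambda\to\widehat M:=\varprojlim_nM\otimes\Lambda_{n+\rho|n},
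\end{equation}
and $K(\fU_Y)\to K(\fU_{Y'})$ is injective for $Y\subset Y'$.

\begin{lemma}\label{saturated}
The map $T_Y\to K(\fU_Y)$ is injective. Its target and its cokernel are torsion free over $R$.
\end{lemma}
\begin{proof}
It suffices to prove this for \eqref{hat}. Injectivity follows from Lemma \ref{super}(2). The module $\widehat M$ is torsion free, because $M$ is projective and $\Lambda_{v|n}$ is a free abelian group. Suppose that $0\neq p\in R$, that $\xi\in\widehat M$, and that $p\xi=\eta\in M\otimes\Lambda$. Then $\eta$ vanishes in $(M/pM)\otimes P_{n+\rho|n}$ for every $n$. By Lemma \ref{super}(2) for $M/pM$, we have $\eta=p\eta'$ with $\eta'\in M\otimes\Lambda$. Hence $\xi=\eta'$.
\end{proof}

\subsection{The Relations}\label{sec:relations}
Let $u=[\U_0]$. Define
$$e_k=E(\cL^k),\qquad f_k=\det\U_0*F(\cL^{k-r})[r],\qquad h(z)=q^r\frac{\wedge(u/qz)}{\wedge(u/z)}.$$
Let $h^+(z)$ and $h^-(z)$ be the expansions of $h(z)$ at $\infty$ and at $0$. Their constant terms are $q^r$ and $1$.

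\begin{proposition}\label{relations}
The classes of $e_k$, $f_k$ and the series $h^\pm(z)$ satisfy the relations of $\bU_r$ in $K(\fU_r)$, and they commute with $d$.
\end{proposition}
\begin{proof}
The group $K(\fU_r)$ is torsion free. So \eqref{EE} and its opposite follow from Theorem \ref{hall} and the monoidality of $E$ and $F$.

Put $\kappa=(1-q_1)(1-q_2)$ and $u'=[\U_0']$. The derived fiber of $\cL\otimes O/\fm$ has class $\kappa\cL$. Hence
\begin{equation}\label{shift}
u'=u+\kappa\cL\ \text{ for }e_k,\qquad u'=u-\kappa\cL\ \text{ for }f_k.
\end{equation}
Left multiplication by $c\in\Lambda$ multiplies a kernel by $c(u)$, and right multiplication multiplies it by $c(u')$. The class $\kappa\cL$ has trivial determinant, so $d$ commutes with $e_k$ and $f_k$. We have $\wedge(\kappa\cL/w)=\zeta(\cL/w)^{-1}$. By \eqref{zeta}, on the support of $e_k$,
$$h(w)|_u=h(w)|_{u'}\,\frac{\zeta(w/\cL)}{\zeta(\cL/w)}=-h(w)|_{u'}\,\frac{g(\cL,w)}{g(w,\cL)}.$$
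This is \eqref{EH}. The same computation gives the opposite relation for $f_k$.

It remains to prove \eqref{EF}. Put $\tilde f_l=F(\cL^l)$. By Lemma \ref{square}, the commutator $[e_k,\tilde f_l]$ vanishes on $Y_{1,1}\setminus Y_{0,0}$. By \eqref{ses} and \eqref{lim}, it is the push-forward along the diagonal of a class in $\varprojlim_nK(\X_{\leq n})$. By Lemma \ref{limit} this group is $K(\Perf(\X))$. The category $\fU_r$ acts on $\Perf(\X)$ by $p_{1*}(\cK\otimes p_2^*-)$. So the class in question is the value of the commutator on $1$.

The correspondence for $\tilde f_l$ is the derived projectivization of $\U_0$, with tautological quotient $\cL$. By duality, the correspondence for $e_k$ is the derived projectivization of $\U_0^\vee[1]$, with tautological quotient $(q\cL)^{-1}$. Put
$$\mathsf a(z)=\wedge(qzu^\vee)=(-qz)^rd^{-1}\wedge(u/qz),\qquad\mathsf b(w)=\wedge(u/w)^{-1}.$$
For a Laurent polynomial $\phi$ we have
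\begin{equation}\label{residue}
p_{1*}\phi(\cL)=\oint\phi(w)\mathsf b(w)\ \text{ for }\tilde f,\qquad p_{1*}\phi(\cL)=-\oint\phi(z)\mathsf a(z)\ \text{ for }e.
\end{equation}
Indeed, by the proof of Lemma \ref{fiber} with $a=b=0$, these identities can be checked on the charts. There they follow from the Koszul resolution in a projective bundle. The sign in the second one appears because $z\mapsto1/qz$ exchanges $0$ and $\infty$.

By \eqref{shift}, \eqref{residue} and \eqref{zeta}, both $e_k\tilde f_l(1)$ and $\tilde f_le_k(1)$ are equal to
$$-\oint\oint z^kw^l\,\mathsf a(z)\,\mathsf b(w)\,\zeta(z/w).$$
In the first case $\zeta$ is expanded in $w$, and in the second case it is expanded in $z$. The two expansions agree when $(z,w)$ is near $(\infty,0)$ or $(0,\infty)$. They differ near $(\infty,\infty)$ and near $(0,0)$, with opposite signs. The expansion of $\zeta(x)$ at $0$ minus its expansion at $\infty$ is $\frac\kappa{1-q}(\delta(x)-\delta(qx))$. Therefore
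$$[e_k,\tilde f_l]=\frac\kappa{q-1}\oint z^{k+l}\bigl(\mathsf a(z)\mathsf b(z)-q^l\mathsf a(z)\mathsf b(qz)\bigr).$$
The product $\mathsf a(z)\mathsf b(qz)=(-qz)^rd^{-1}$ is a monomial, so it contributes zero. Also $\mathsf a(z)\mathsf b(z)=(-z)^rd^{-1}h(z)$. Since $f_l=(-1)^rd\tilde f_{l-r}$, we get
$$[e_k,f_l]=\frac\kappa{q-1}\oint z^{k+l}h(z),$$
which is \eqref{EF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The category and the functors in (1) were constructed in Section \ref{sec:category}. Each graded piece of $K(\fU_r)$ is the union of the groups $K(\fU_Y)$. So (3) follows from \eqref{hat}, and the injectivity in (2) follows from Lemma \ref{saturated}.

Proposition \ref{relations} gives a homomorphism $\Phi:\bU_r[d^{\pm1}]\to K(\fU_r)\otimes_R\FF$. The coefficients of $\log(q^{-r}h^+(z))$ and $\log h^-(z)$ are nonzero multiples of the power sums of $u$ and $u^\vee$. Hence $\Phi$ identifies $\bU^0[d^{\pm1}]$ with $\FF\otimes\Lambda$. By Theorem \ref{hall} and Lemma \ref{saturated}, the composite
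$$\bU^+\otimes\bU^0[d^{\pm1}]\otimes\bU^-\longrightarrow\bU_r[d^{\pm1}]\xrightarrow{\ \Phi\ }K(\fU_r)\otimes_R\FF$$
is injective with image $\bU_r^R\otimes_R\FF$. The first arrow is surjective, so $\Phi$ is an isomorphism onto this image. Since $K(\fU_r)/\bU_r^R$ is torsion free,
$$\bU_r^R=K(\fU_r)\cap(\bU_r^R\otimes_R\FF).$$
Thus $\bU_r^R$ is a subring. This proves (2).

For (4), take the full subcategory of objects whose class lies in $\bU_r^R$. It is stable, and it is monoidal by (2). It contains $X\oplus X[1]$ for every $X$, so it is dense. Its Grothendieck group is $\bU_r^R$ by \cite[Theorem 2.1 and Corollary 2.3]{T2}.
\end{proof}

\section{The Action on Moduli Spaces}\label{sec:action}

\begin{proof}[Proof of Theorem \ref{action}]
(1) Let $\mathcal Y(B)$ be the space of pairs $(x,\mathcal F)$, where $x\in S(B)$ and $\mathcal F$ is a perfect complex of rank $r$ and Tor-amplitude $[-1,0]$ on $S_B$. Let $\mathcal Y^\circ(B)$ be the space of pairs consisting of $x$ and a perfect complex on $S_B\setminus x$. The formal coordinates at $x$ form a $\Gamma$-torsor, so there are restriction maps $\mathcal Y\to\X$ and $\mathcal Y^\circ\to\X^\circ$. Perfect complexes on $S_B$ are glued from perfect complexes on $S_B\setminus x$ and on the formal disk, by the derived Beauville--Laszlo theorem \cite[Section 7.4]{L}. That is,
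$$\mathcal Y=\X\times_{\X^\circ}\mathcal Y^\circ.$$
Hence our correspondences pull back to correspondences on $\mathcal Y$, compatibly with composition. A kernel $\cK$ acts by $p_{1*}(\cK\otimes p_2^*-)$. This preserves perfect complexes, since $p_1$ is proper and $\cK$ is perfect relative to $p_1$ \cite[Section 6.1]{L}. Passing to the limit over $n$, we obtain an action of $\fU_r$ on $\Perf(\mathcal Y)$.

The stack $\mathfrak M\times S$ is open in $\mathcal Y$. By Lemma \ref{lattice}, a modification of a torsion free sheaf is a torsion free sheaf with the same double dual. So this open substack is preserved by the groupoid, and the action restricts to it.

(2) Replace $\X^\circ$ by the prestack of perfect complexes on $D_B^\circ$ with an extension of the determinant to a line bundle on the disk. This gives a groupoid $\Hk^{det}\to\Hk$ over $\X$. It parameterizes modifications together with an extension of $\det\varphi$ to an isomorphism $\det\U\cong\det\U'$.

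Let $\mathrm{Gr}$ be the space of line bundles on the disk trivialized on $D_B^\circ$. It is open in the space of modifications of $O$, so it is an ind-scheme by Proposition \ref{indproper}. For classical $B$ it is a point, because $t_1,t_2$ is a regular sequence in $O_B$. The stack $\Hk^{det}$ is the fiber of $\det:\Hk\to\mathrm{Gr}$ over this point. Each correspondence maps to a finite stage of $\mathrm{Gr}$. So the truncated fibers of the correspondences $\tau_{\leq k}\Hk^{(N)}|_{\X_{\leq n}}$ form a cofinal system for $\Hk^{det}$, with the same classical truncations as before.

We define $\fU_r^{det}$ as in Section \ref{sec:category}. Push-forward gives a monoidal functor $\fU_r^{det}\to\fU_r$. By Lemma \ref{heart} it is $t$-exact and is an equivalence on hearts. By Lemma \ref{limit} it is an isomorphism on Grothendieck groups. The gluing argument of (1), applied also to the determinant, shows that $\Hk^{det}$ acts on the product of $S$ with the stack of sheaves with fixed determinant. This gives the action of $\fU_r^{det}$.

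(3) For projective $S$, the stack of torsion free sheaves of rank one with trivialized determinant is $\bigsqcup_nS^{[n]}$. It is smooth and classical, because the trace-free $\Hom$ and $\mathrm{Ext}^2$ of an ideal sheaf vanish. For quasi-projective $S$, choose a smooth compactification $\bar S$. Then $\bigsqcup_nS^{[n]}\times S$ is open in $\bigsqcup_n\bar S^{[n]}\times\bar S$ and is preserved by the groupoid. An object of degree $a-b$ changes $n$ by $a-b$, so the direct sum over $n$ is preserved.

The correspondences for $e_k$ and $f_k$ are classical by Lemma \ref{flat}, so they lift to $\Hk^{det}$. Their pull-backs are the derived projectivizations of $\mathcal I_{n+1}^\vee[1]$ over $S^{[n+1]}\times S$ and of $\mathcal I_n$ over $S^{[n]}\times S$. Both are quasi-smooth of virtual dimension $2n+2$. Both have classical truncation $S^{[n,n+1]}$, which has this dimension. Hence both are equal to $S^{[n,n+1]}$. As $\det\mathcal I_n$ is trivial, the kernels are $\cL^k$ and $\cL^{k-1}[1]$.
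\end{proof}

\appendix
\section{Grothendieck Groups of Increasing Unions}

\begin{lemma}\label{limit}
Let $\mathcal D$ be $\fU_Y$, or its analogue for $\Hk^{det}$, or $\Perf(\X)$ with $Y=Y_{0,0}$. Then $K(\mathcal D)\to\varprojlim_mK(Y_m)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\cA$ be the heart of $\mathcal D$. A family of objects has a direct sum in $\mathcal D$ if only finitely many of them are nonzero on each $Y_m$. All sums below are of this kind.

We first show that $K(\cA)\to K(\mathcal D)$ is surjective. Let $X$ lie in degrees $\geq0$, with cohomology sheaves $H^i$. Put $X'=\bigoplus_{i\geq1}\tau^{\geq i}X$. The truncation triangles add up to an exact triangle
$$\bigoplus_iH^i[-i]\to X\oplus X'\to X'.$$
Let $X''$ be the sum of the $H^i[-j]$ with $0\leq j<i$ and $j\equiv i$ modulo $2$. Then
$$X''\oplus\bigoplus_iH^i[-i]\cong X''[-2]\oplus H^{even}\oplus H^{odd}[-1].$$
Hence $[X]=[H^{even}]-[H^{odd}]$. Objects in degrees $\leq0$ are treated in the same way. It now suffices to show that $K(\cA)\to\varprojlim K(Y_m)$ is bijective.

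Let $\cA^m\subset\cA$ consist of the objects which vanish on $Y_m$. For $m\ll0$ this is $\cA$. By (C2), objects and subobjects extend from $Y_m$ to $Y_{m+1}$, and hence step by step to $Y$. So restriction to $Y_m$ is a Serre quotient. With d\'evissage we get exact sequences
\begin{equation}\label{step}
K(\cA^{m+1})\to K(\cA^m)\to K(Y_{m+1}\setminus Y_m)\to0.
\end{equation}
Given a compatible system of classes, \eqref{step} lets us choose inductively $P_m,Q_m\in\cA^m$ such that $\sum_{j<m}([P_j]-[Q_j])$ is the given class on $Y_m$. Then $[\bigoplus P_m]-[\bigoplus Q_m]$ maps to the given system. This proves surjectivity.

Let $\xi\in K(\cA)$ vanish on every $Y_m$. Since $Y_m$ is pure, $K(Y_{m+1}\setminus Y_m)$ injects into $K(Y_{m+1})$. Choose $m_0$ with $\cA^{m_0}=\cA$. By \eqref{step} there are classes $\xi_m=[P_m]-[Q_m]\in K(\cA^m)$ for $m\geq m_0$, such that $\xi_{m_0}=\xi$ and $\xi_{m+1}$ maps to $\xi_m$. Thus
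$$[P_m\oplus Q_{m+1}]=[Q_m\oplus P_{m+1}]\quad\text{in }K(\cA^m).$$
By Heller's criterion, an equality $[P]=[Q]$ in an abelian category is witnessed by two short exact sequences $0\to A\to P\oplus B\to C\to0$ and $0\to A\to Q\oplus B\to C\to0$. We take the direct sum of such sequences over $m\geq m_0$. This gives
$$\Bigl[\bigoplus_{m\geq m_0}P_m\Bigr]+\Bigl[\bigoplus_{m>m_0}Q_m\Bigr]=\Bigl[\bigoplus_{m\geq m_0}Q_m\Bigr]+\Bigl[\bigoplus_{m>m_0}P_m\Bigr]$$
in $K(\cA)$. Therefore $\xi=0$.
\end{proof}

\end{document}
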